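# The logarithmic Picard variety in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the logarithmic Picard group of a proper, log smooth, saturated, vertical morphism of any relative dimension, over any noetherian base. It is algebraic in the logarithmic sense and has the Néron mapping property. For projective morphisms its numerically trivial part is proper. In characteristic zero, and more generally when the Picard space is smooth along its zero section, the identity component is then a log abelian variety. Previously such results were known in the algebraic category for curves.

## 1. Introduction

Log schemes are fine and saturated (fs), and sheaves are taken in the strict étale topology. Let $S$ be noetherian. A *degeneration* is a proper, log smooth, saturated, vertical morphism $f:X\to S$ with geometrically connected fibres of dimension $n\ge1$. Semistable and polystable families are examples. We do not assume that any fibre is smooth or smoothable.

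Wise [W] proved that the morphisms from $X$ to a suitable algebraic stack with a log structure form a logarithmic algebraic stack. The most basic target not covered by his theorem is $B\mathbb G_{\log}$, where $\mathbb G_{\log}(T)=\Gamma(T,M_T^{gp})$. Kato and Illusie [Il, §3.3] proposed $\mathbb G_{\log}$-torsors as the basis of a logarithmic Picard theory, in which the Picard variety should remain a proper group when $X$ degenerates.

**Previous results.**

- Olsson [Ol2, Theorem 4.4] proved an algebraicity theorem with the log structure of the base held fixed. This does not yield a proper object.
- Kajiwara, Kato and Nakayama [KKN1] constructed *complex analytic* log Picard varieties under Hodge-theoretic hypotheses. Fujisawa and Nakayama [FN] verified those hypotheses for projective families that are semistable or have a base of log rank one.
- Following Kajiwara [Kaj], Molcho and Wise [MW] solved the algebraic problem *for curves*, using torsors of "bounded monodromy". The Néron property for curves is proved in [HMOP].
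- Over a non-archimedean field there are rigid analytic Picard varieties [HL, Li].

Molcho and Wise leave higher dimension open, noting that they "do not yet understand the higher dimensional analogue of the bounded monodromy condition". We show that the condition can be imposed in codimension one (Definition 2.1). Let $\operatorname{LogPic}=\operatorname{LogPic}_{X/S}$ be the sheaf on log schemes $T/S$ associated with the isomorphism classes of $M_{X_T}^{gp}$-torsors satisfying it.

A *log point* is a log scheme whose underlying scheme is the spectrum of an algebraically closed field. A *refinement* of it is another log point mapping to it. A *trait* is the spectrum of a complete discrete valuation ring $R$ with algebraically closed residue field, together with a sharp chart $Q\to R$ whose elements with nonzero image form a face $\mathbb N\pi$, where $\pi$ maps to a uniformizer. To *enlarge* a trait is to enlarge $Q$ inside $Q^{gp}$ without changing the generic point.

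The subgroups $\operatorname{LogPic}^0\subset\operatorname{LogPic}^\tau$ of algebraically and numerically trivial classes are defined in §5.

**Theorem A.** *Let $f$ be a degeneration.*

1. *For each $T/S$, the restriction of $\operatorname{LogPic}$ to strict $T$-schemes is an algebraic space locally of finite presentation over $T$.*
2. *The diagonal of $\operatorname{LogPic}$ is representable by algebraic spaces with log structure. There is a log smooth surjection onto $\operatorname{LogPic}$ from a log scheme locally of finite type over $S$.*
3. *(Valuative criterion.) For a trait $T/S$ with generic point $\eta$, the map $\operatorname{LogPic}(T)\to\operatorname{LogPic}(\eta)$ is injective. Every class over $\eta$ extends to an enlargement of $T$.*
4. *(Néron property.) If $T/S$ is log regular and $U\subset T$ is its locus of trivial log structure, then $\operatorname{LogPic}(T)=\operatorname{Pic}_{X/S}(U)$.*
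5. *$\operatorname{LogPic}^\tau$ is open and closed in $\operatorname{LogPic}$. For each log point $t$, the group $\operatorname{LogPic}(t)/\operatorname{LogPic}^0(t)$ is finitely generated.*

**Theorem B.** *If $f$ is projective, the diagonal of $\operatorname{LogPic}$ is finite and $\operatorname{LogPic}^\tau$ is proper. That is, in addition to the valuative criterion, there is a log scheme $W$ of finite type over $S$ with a map $W\to\operatorname{LogPic}^\tau$ to which every log point of $\operatorname{LogPic}^\tau$ lifts after refinement.*

**Theorem C.** *Let $f$ be projective. Suppose that $\operatorname{Pic}_{X/S}$ is smooth along its zero section; this holds if $S$ has characteristic zero, or if $H^2(X_s,\mathcal O)=0$ for all $s$. Then $\operatorname{LogPic}^0$ is a log abelian variety in the sense of [KKN2], with semiabelian part $\operatorname{Pic}^0_{X/S}$.*

*Without the smoothness hypothesis, if $S$ is a log point, there is a log abelian variety over $S$ with the same log points as $\operatorname{LogPic}^0$.*

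Theorems A and B hold in all characteristics, including mixed characteristic. We do not prove that the classes with a fixed Hilbert polynomial form a bounded family.

The proof has three main ingredients. Partial normalizations give a proper base change theorem for torsors of bounded monodromy (§2). A local purity theorem gives the valuative criterion (§4). A Hodge index argument produces the period lattice (§6). The left adjoint $f_!$ of [W] is used to represent the diagonal.

**Notation and standard facts.** On $X_T$ put
$$\mathcal M=M_{X_T}^{gp},\qquad \mathcal N=(f^*M_T)^{gp},\qquad \Lambda=\mathcal M/\mathcal N .$$
A bar denotes the quotient by $\mathcal O^*$. The sheaf $\Lambda$ and the underlying scheme of $X_T$ do not depend on the log structure of $T$. Our data are locally of finite presentation, so we assume test schemes noetherian when convenient. We use the following facts.

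- **(P)** On a proper scheme over a henselian local ring, an étale sheaf of sets has the same global sections as its restriction to the closed fibre [SGA4, XII].
- **(N)** $H^1(Z,\mathbb Z^r)=0$ for $Z$ normal and noetherian.
- **(R)** Let $Z$ be strictly local and log regular, with monoid $P$ and locus of trivial log structure $Z^\circ$. Then $Z$ and the closures of its strata are normal, and $\mathcal O^*(Z^\circ)=\mathcal O^*(Z)\times P^{gp}$ [Ka]. The boundary divisors generate $\operatorname{Cl}(Z)$, so $\operatorname{Pic}(Z^\circ)=0$ [GR, Is].

## 2. Bounded monodromy

### Local structure

Let $x$ be a geometric point of $X_T$ over $t$. Put $Q=\overline M_{T,t}$ and $P=\overline M_{X_T,x}$. Near $x$, the scheme $X_T$ is strict and smooth over $T\times_{\operatorname{Spec}\mathbb Z[Q]}\operatorname{Spec}\mathbb Z[P]$.

Since $Q\to P$ is saturated, $\Lambda_x$ is torsion free, and $P$ is a free $Q$-set whose basis $B$ is the union of the faces meeting $Q$ in $0$ ([Ts], [Og, I.4]). By verticality $B\to\Lambda_x$ is bijective. These faces therefore form a complete fan $\Sigma$ in $\Lambda_x$.

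Thus $f$ is flat, and up to smooth factors its fibres are locally reduced unions of toric varieties glued along toric strata. By induction on the strata, the fibres are seminormal, and in characteristic zero they are Du Bois. We record three further consequences.

**(a)** The maximal cones $\beta$ of $\Sigma$ correspond to the branches of $X_t$ at $x$. The quotient by the corresponding face is a retraction $\rho_\beta:P\to Q$.

**(b)** A *node* is a geometric point $e$ where $\Lambda$ has rank one. There the fibre has two branches, and the monoid is generated over $Q$ by two elements whose sum is the *length* $\ell_e\in Q\smallsetminus0$. A wall between $\beta$ and $\beta'$ determines a node $e$ generizing $x$, and
$$\rho_{\beta'}(p)-\rho_\beta(p)=p(e)\,\ell_e\qquad(p\in P^{gp}).$$
Here the *slope* $p(e)\in\mathbb Z$ is the value on $p$ of the primitive normal to the wall. These normals span the dual of $\Lambda_x\otimes\mathbb Q$. Hence sections of $\Lambda$ are determined by their slopes, and the maps $\rho_\beta$ are jointly injective on $P^{gp}$.

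**(c)** Let $F$ be a face of $Q$, and let $\langle F\rangle$ be the face of $P$ that it generates. Apply (a) to $Q/F\to P/\langle F\rangle$. The maximal faces $\Phi$ with $\Phi\cap Q=F$ are then exactly those with $P/\Phi=Q/F$.

We have $\Phi=F+(\Phi\cap B)$. So the image of $\Phi$ in $\Lambda_x$ is a convex union of maximal cones of $\Sigma$, namely those $\beta$ for which $\rho_\beta$ modulo $F$ is the quotient by $\Phi$. Adjacent cones belong to the same $\Phi$ if and only if the length of their wall lies in $F$. By convexity, the cones belonging to $\Phi$ are connected through such walls.

### The definition

Let $t$ be a log point with monoid $Q$, and let $\coprod_v\widetilde X_v$ be the normalization of $X_t$. A *node stratum* is a connected component of the locus of nodes. A *dual graph* $\Gamma$ has the components $v$ as vertices, and as edges any finite set of nodes meeting every node stratum. It is connected, by (b).

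The $\rho_\beta$ define a map from $\overline{\mathcal M}$ to the constant sheaf $Q^{gp}$ on $\widetilde X_v$. Let $\mathcal P$ be an $\overline{\mathcal M}$-torsor on $X_t$. By (N) we may choose trivializations $p_v$ of the induced $Q^{gp}$-torsors. For an oriented edge $e$, from a branch $\beta$ of $v$ to a branch $\beta'$ of $v'$, choose $z\in\mathcal P_e$ and set
$$\delta_e=(\rho_{\beta'}z-p_{v'})-(\rho_\beta z-p_v)\in Q^{gp}.$$
Changing $z$ changes $\delta_e$ by a multiple of $\ell_e$. For a cycle (closed path) $\gamma$ put $\mu(\gamma)=\sum_{e\in\gamma}\delta_e$ and $\ell(\gamma)=\sum_{e\in\gamma}\ell_e$. Write $|a|\le b$ for $b\pm a\in Q$.

**Definition 2.1.** The torsor $\mathcal P$ is *bounded* if for each cycle $\gamma$ there is an integer $N$ with $|\mu(\gamma)|\le N\ell(\gamma)$. A torsor on $X_T$ under $\mathcal M$, $\overline{\mathcal M}$, $\mathcal N$ or $\overline{\mathcal N}$ is *bounded* if it induces a bounded $\overline{\mathcal M}$-torsor on every geometric fibre.

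Equivalently, $\mu(\gamma)\in F^{gp}$ for every face $F$ containing $\ell(\gamma)$. It suffices to test simple cycles. The condition is preserved by products, roots and base change. For curves it is the condition of [MW]. Lemma 2.2 shows that it does not depend on $\Gamma$.

### Partial normalizations

Suppose $T$ has a chart $Q$, and let $F$ be a face. Let $T_F\subset T$ be the closed subscheme cut out by $Q\smallsetminus F$. Define a functor $X^F$ on schemes $Z$ over $X_{T_F}$. Its $Z$-points are the homomorphisms
$$\rho:\overline M_{X_T}|_Z\to Q/F$$
under $Q$ that are quotients by a face on every stalk, and such that every local section $m$ with $\rho(m)\neq0$ maps to $0$ in $\mathcal O_Z$.

By (c), $X^F$ is étale locally the disjoint union of the closed subschemes $V(P\smallsetminus\Phi)$, for $\Phi$ maximal over $F$. So it is represented by a finite morphism $\nu^F:X^F\to X_T$ of finite presentation. Its formation commutes with strict base change.

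**Lemma 2.2.** *Over a log point, $\rho_*\mathcal P$ is trivial on $X_t^F$ if and only if $\mu(\gamma)\in F^{gp}$ whenever $\ell(\gamma)\in F$. Hence $\mathcal P$ is bounded if and only if $\rho_*\mathcal P$ is trivial on $X_t^F$ for every $F$.*

*Likewise, a $\mathbb Z$-torsor on $X_t$ is trivial on $X_t^F$ if and only if its monodromy vanishes whenever $\ell(\gamma)\in F$.*

*Proof.* A section of a locally constant sheaf on $X^F_t$ is a section on the normalization whose values agree on all branches through each point. By (c), it suffices to check agreement at nodes with length in $F$. Agreement is an open and closed condition on each node stratum. So a section exists exactly when $\delta$ modulo $F^{gp}$ is a coboundary on the subgraph of edges with length in $F$. ∎

**Proposition 2.3.** *Let $T$ be strictly henselian, with closed point $t$. Restriction is an equivalence between bounded $\overline{\mathcal M}$-torsors on $X_T$ and on $X_t$. The same holds for $\overline{\mathcal N}$-torsors. For arbitrary $T$, boundedness is an open condition.*

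*Proof.* Take the chart $Q=\overline M_{T,t}$. Full faithfulness is (P). Consider the map
$$\overline{\mathcal M}\longrightarrow\mathcal G=\bigoplus_F\nu^F_*(Q^{gp}/F^{gp}).$$
Over a point of $T$ with monoid $Q/F$, its $F$-component is $(\rho_\beta)_\beta$. The map is therefore injective, by (b).

By Lemma 2.2, a bounded torsor on $X_t$ induces the trivial $\mathcal G$-torsor. It is thus the torsor of lifts of a section of $\mathcal G/\overline{\mathcal M}$ on $X_t$. By (P), this section extends to $X_T$, and so does the torsor.

Next let $\mathcal P$ be a torsor on $X_T$ that is bounded at $t$. By (P), $\rho_*\mathcal P$ is trivial on all of $X^F$, for each $F$. So $\mathcal P$ is bounded on every fibre. These finitely many trivializations spread from a strict localization to an étale neighbourhood, which proves openness.

Finally, an $\overline{\mathcal N}$-torsor is an $\overline{\mathcal M}$-torsor together with a section of the induced $\Lambda$-torsor. Such sections extend uniquely, by (P). ∎

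### Two lemmas

**Lemma 2.4.** *Let $\mathcal F$ be a constructible sheaf on $X$ whose stalks are finitely generated free abelian groups, and let $i\le1$. For geometric points $s$, the groups $H^i(X_s,\mathcal F)$ are finitely generated and unchanged by extension of the algebraically closed field.*

*If $S$ is integral, then after a dominant base change of finite type, some subgroup of $H^i(X,\mathcal F)$ restricts isomorphically onto $H^i(X_s,\mathcal F)$ for every $s$.*

*Proof.* A constructible sheaf embeds in a finite sum of direct images of constant sheaves under finite maps [SGA4, IX.2.14]. By Stein factorization, $f_*$ therefore preserves constructibility. It commutes with base change, by (P). This treats $i=0$.

Over an algebraically closed field we may embed $\mathcal F$ in $\mathcal G=\bigoplus p_{j*}\mathbb Z^{r_j}$, with each $p_j:Z_j\to X_s$ finite and $Z_j$ normal. By (N),
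$$H^1(X_s,\mathcal F)=\operatorname{coker}\big(H^0(X_s,\mathcal G)\to H^0(X_s,\mathcal G/\mathcal F)\big).$$
For the last assertion, spread this embedding out from the geometric generic fibre, keeping the fibres of $Z_j$ geometrically normal. ∎

For a log point $t$, put
$$\Omega_t=H^0(X_t,\Lambda),\qquad H_t=\operatorname{Hom}(H^1(X_t,\mathbb Z),\mathbb Z).$$
Then $H^1(X_t,\overline{\mathcal N})=\operatorname{Hom}(H_t,Q^{gp})$. By Lemma 2.2 with $F=Q$, the map $H_1(\Gamma)\to H_t$ has finite cokernel.

The connecting map $\partial:\Omega_t\to H^1(X_t,\mathcal N)$ gives a pairing $H_t\times\Omega_t\to Q^{gp}$. We fix the sign of $\partial$ so that
$$\langle\gamma,\omega\rangle=\sum_{e\in\gamma}\omega(e)\ell_e .\tag{1}$$
On $\widetilde X_v$, the retraction $\rho$ turns $\omega$ into a Cartier divisor $D_v(\omega)=\sum\omega(D)D$. The sum is over the prime divisors lying above node strata, and $\omega(D)$ is the slope leaving $v$. Up to a universal sign, $D_v(\omega)$ represents the line bundle that $\partial\omega$ induces on $\widetilde X_v$.

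**Lemma 2.5 (maximum principle).** *A section $\varphi\in H^0(X_t,\overline{\mathcal M})$ whose line bundle is numerically trivial lies in $Q^{gp}$. Consequently $f_*\mathcal M=M_T^{gp}$ for every $T$.*

*Proof.* Choose a local homomorphism $h:Q\to\mathbb N$ and a vertex $v$ at which $h(\rho\varphi)$ is minimal. Then $D_v(\varphi)$ is effective and numerically trivial, hence zero. So all slopes at $v$ vanish, and the neighbours of $v$ are also minimal. As $\Gamma$ is connected, all slopes vanish.

It follows that $f_*\mathcal M=f_*\mathcal N$. This equals $M_T^{gp}$ because $f$ is proper and flat with reduced connected geometric fibres. ∎

## 3. Algebraicity

**Proof of A(1).** Let $\mathfrak T$ be the stack of bounded $\overline{\mathcal M}$-torsors on strict $T$-schemes. By Proposition 2.3, its stalk at a geometric point is the groupoid of bounded torsors on the fibre. By Lemma 2.4, this groupoid is unchanged by field extension. So $\mathfrak T$ is pulled back from the small étale site of $T$, and is an algebraic stack étale over $T$.

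The lifts of an $\overline{\mathcal M}$-torsor to an $\mathcal M$-torsor are the sections of a $\mathbb G_m$-gerbe. The stack of such sections is algebraic and locally of finite presentation [HR, Theorem 1.2]. Hence so is the stack of bounded $\mathcal M$-torsors.

By Lemma 2.5 its inertia is $M_T^{gp}$. This is an extension of an étale group space by $\mathbb G_m$, so it is smooth. The stack is therefore a smooth gerbe over an algebraic space, which is its étale sheaf of isomorphism classes. ∎

**Proof of A(2): the diagonal.** Let $\mathcal E$ be an $\mathcal M$-torsor on $X_T$. Let $Z\subset T$ be the subfunctor on which $\mathcal E$ is trivial locally on the base. By Lemma 2.5, $Z$ is the sheaf of sections of $\mathcal E$ modulo $\mathbb G_{\log}$. We construct it in three steps.

*Step 1.* By (P), the sections of the induced $\Lambda$-torsor are represented by an algebraic space $Z_1$, strict and étale over $T$. Over $Z_1$, the torsor $\overline{\mathcal E}$ reduces to an $\overline{\mathcal N}$-torsor $\mathcal A$.

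*Step 2.* Let $Z_2\subset Z_1$ be the subfunctor on which $\mathcal A$ is trivial locally on the base. View $\mathcal A$ as an extension $E$ of $\mathbb Z$ by $\overline{\mathcal N}$. By [W, §4.1], $f^{-1}$ has a left adjoint $f_!$ commuting with base change. Since the fibres are connected, we obtain an exact sequence
$$0\to K\to\overline M_{Z_1}^{gp}\to f_!E\to\mathbb Z\to0 .$$
By adjunction, the pushout of $\mathcal A$ along a homomorphism from $\overline M^{gp}_{Z_1}$ is trivial locally on the base exactly when that homomorphism kills $K$. This remains true after any base change.

Near a geometric point $z$, let $K'\subset K$ be generated by finitely many sections that generate $K_z$. The pushout to $\overline M^{gp}_{Z_1}/K'$ is trivial over $z$, hence near $z$ by (P). So $K=K'$ near $z$.

Locally, then, $Z_2$ is the locus where finitely many elements $k_i\in Q^{gp}$ become units, for a chart $Q$. It is represented by the base change along $Q\to(Q+\sum\mathbb Zk_i)^{sat}$. This is affine and of finite presentation over $Z_1$.

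*Step 3.* Over $Z_2$, a local trivialization of $\mathcal A$ reduces $\mathcal E$ to a line bundle, unique up to line bundles from the base. This defines a map $Z_2\to\operatorname{Pic}_{X/S}$, and $Z$ is the preimage of the zero section. ∎

**Proof of A(2): the cover.** Choose a smooth atlas $V$ of Olsson's stack of fs log structures over $S$ [Ol1]. Then $V$ is log smooth over $S$, and every $T/S$ étale locally has a strict map to $V$. Let $W$ be an étale atlas of the algebraic space that A(1) attaches to $V$. The map $W\to\operatorname{LogPic}$ is surjective. It is representable and locally of finite presentation, because the diagonal is.

To check the lifting property, take a strict square-zero extension $T_0\subset T$, a map $T_0\to W$, and a compatible torsor $\mathcal E$ on $X_T$. Locally, extend $T_0\to V$ to $T$. Write $T^\flat$ for $T$ with the log structure of $V$.

The map to $W$ gives a torsor $\mathcal E_0^\flat$ over $T_0^\flat$. Its $\overline{\mathcal M}$-torsor extends uniquely over $T^\flat$. The $\mathbb G_m$-gerbe of lifts of this extension maps to the gerbe of lifts of $\overline{\mathcal E}$, and a morphism of $\mathbb G_m$-gerbes is an equivalence. So $\mathcal E$ comes from an extension of $\mathcal E_0^\flat$ over $T^\flat$. This gives the required map $T\to W$. ∎

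## 4. Purity

Traits are plentiful. Suppose we are given a map from $\operatorname{Spec}R$ to the underlying scheme of a log scheme $T_0$, and a compatible fs log structure $K^*\times N$ on the fraction field $K$. The monoid
$$\{(i,q)\in\mathbb Z\pi\times N: q\ne0\text{ or }i\ge0\}$$
maps to $R$. Any sufficiently large fs submonoid makes $\operatorname{Spec}R$ a trait over $T_0$ with the given generic point. An *extension* of a trait is another trait, finite and surjective over it. For example, $R[\pi^{1/m}]$ with the chart $\frac1mQ$ is an extension.

**Theorem 4.1.** *Let $T$ be a trait and $j:X_\eta\to X_T$ the inclusion. For $\mathcal F=\mathcal M$ and for $\mathcal F=\mathbb Z$, we have $j_*\mathcal F=\mathcal F$ and $R^1j_*\mathcal F=0$. Thus $\mathcal F$-torsors on $X_T$ and on $X_\eta$ form equivalent categories.*

*Proof.* Let $Z$ be the strict localization of $X_T$ at a point of the closed fibre, with monoid $P$. Put $F=\mathbb N\pi$ and $\Phi_0=\langle F\rangle$. For each face $\Phi$ with $\Phi\cap Q=F$, put $Z_\Phi=V(P\smallsetminus\Phi)$.

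With the chart $\Phi$, the scheme $Z_\Phi$ is log regular and flat over $R$. It contains $Z_{\Phi_0}$. The ring $R\otimes_{\mathbb Z[Q]}\mathbb Z[P]$ has $R$-basis $B$, and the ideal defining $Z_\Phi$ has basis $B\smallsetminus\Phi$. Hence $Z=\bigcup Z_\Phi$ as a scheme, and intersections of unions of the $Z_\Phi$ are again such unions.

*Step 1. For any nonempty union $W$ of the $Z_\Phi$,*
$$\mathcal O^*(W_\eta)=\mathcal O^*(W)\times\Phi_0^{gp},\qquad\operatorname{Pic}(W_\eta)=0 .$$

First take $W=Z_\Phi$. The boundary divisors meeting $W_\eta$ correspond to the facets of $\Phi$ containing $F$, and these facets intersect in $\Phi_0$. The first formula follows from (R).

By (R), a line bundle on $W_\eta$ is given by a Cartier divisor supported on these boundary divisors. At the generic point of $Z_{\Phi_0}$, this is the divisor of an element of $\Phi^{gp}$. All these boundary divisors pass through that point, so the equality holds on all of $W_\eta$. This proves the second formula.

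In general, write $W=W_1\cup W_2$, where $W_1$, $W_2$ and $W_{12}=W_1\cap W_2$ are smaller nonempty unions. The Mayer–Vietoris sequence reads
$$1\to\mathcal O^*(W_\eta)\to\prod_i\mathcal O^*(W_{i,\eta})\to\mathcal O^*(W_{12,\eta})\to\operatorname{Pic}W_\eta\to\prod_i\operatorname{Pic}W_{i,\eta}.$$
The map $\mathcal O^*(W_1)\to\mathcal O^*(W_{12})$ is surjective because the rings are local. Induction gives both formulas.

*Step 2. We have $H^0(Z_\eta,\overline{\mathcal M})=P^{gp}/\Phi_0^{gp}$ and $H^1(Z_\eta,\overline{\mathcal M})=0$.*

An $\overline{\mathcal M}$-torsor induces a torsor under the constant group $P^{gp}/\Phi^{gp}$ on each $Z_{\Phi,\eta}$. This scheme is connected and normal, so the induced torsor is trivial. A section over the closed stratum $Z_{\Phi_0,\eta}$ therefore exists, and extends uniquely to a compatible system of sections $s_\Phi$.

At a point of the open stratum of $Z_{\Phi,\eta}$, lift $s_\Phi$ to a local section of the original torsor. For every $\Phi'\supset\Phi$, this lift agrees with $s_{\Phi'}$ at the point, hence nearby. So the $s_\Phi$ come from a unique global section. This proves Step 2. The same argument proves the theorem for $\mathbb Z$.

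Together, the two steps give $H^0(Z_\eta,\mathcal M)=\mathcal O^*(Z)\times P^{gp}$ and $H^1(Z_\eta,\mathcal M)=0$. ∎

Étale locally on the base, $f$ has sections through its strict smooth locus. Rigidifying along such a section represents every class in $\operatorname{LogPic}$ by a torsor.

**Proof of A(3).** Injectivity follows from Theorem 4.1. That theorem also extends a bounded torsor on $X_\eta$ to a torsor $\mathcal E$ on $X_T$. It remains to make $\mathcal E$ bounded.

Let $F'$ be a face of $Q$ containing $\pi$. By Lemma 2.2, $\rho_*\overline{\mathcal E}$ is trivial on the geometric generic fibre of $X^{F'}$. It is then trivial on the generic fibre, because $H^1(-,\mathbb Z^r)$ is torsion free. The generic fibre of a strict localization of $X^{F'}$ is a nonempty union of schemes $Z_{\Phi,\eta}$, so it is connected. The trivialization therefore extends over $X^{F'}$.

Hence, for every cycle $\gamma$ of the closed fibre, $\mu(\gamma)$ lies in the group of the face generated by $\ell(\gamma)$ and $\pi$. Enlarge $Q$ by adjoining $\ell_e-\pi$ for each edge with $\ell_e\notin\mathbb N\pi$, and saturate. Now $\pi\le\ell_e$ for every edge, so $\mathcal E$ is bounded. ∎

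**Proof of A(4).** The scheme $X_T$ is log regular. By verticality, its locus of trivial log structure is $X_U$. By (R), $\mathcal M$-torsors on $X_T$ are equivalent to line bundles on $X_U$. The schemes $X^F$ are normal by (R), so every torsor is bounded, by (N) and Lemma 2.2. Rigidify along local sections of $f$ to conclude. ∎

## 5. The logarithmic Néron–Severi group

Let $t$ be a log point. Since $X_t$ is seminormal, $\operatorname{Pic}^0(X_t)_{red}$ is semiabelian, with maximal torus $\operatorname{Hom}(H_t,\mathbb G_m)$ [Ge].

A splitting of $M_t$ shows that every $\mathcal N$-torsor has the form $E\otimes a$, with $E\in\operatorname{Pic}X_t$ and $a\in\operatorname{Hom}(H_t,M_t^{gp})$. The bundle $E$ is well defined modulo the torus, so its class in $\operatorname{NS}(X_t)$ is well defined. We call the torsor *algebraically trivial* if that class is zero. In that case it acquires an algebraically trivial $m$-th root when $Q$ is replaced by $\frac1mQ$.

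Let $\operatorname{LNS}(t)$ be the quotient of $H^1(X_t,\mathcal M)$ by the image of the algebraically trivial $\mathcal N$-torsors. Write $c(\omega)\in\operatorname{NS}(X_t)$ for the class of $\partial\omega$, and put $Y_t=\ker c\subset\Omega_t$. There is an exact sequence
$$0\to\operatorname{NS}(X_t)/c(\Omega_t)\to\operatorname{LNS}(t)\to H^1(X_t,\Lambda).\tag2$$
The outer groups are finitely generated and unchanged by refinement of $t$. So $\operatorname{LNS}(t)$ is finitely generated, and refinement is injective on it.

Define $\operatorname{LogPic}^0$ by requiring the class in $\operatorname{LNS}$ to be zero on every geometric fibre. Define $\operatorname{LogPic}^\tau$ by requiring it to be torsion.

**Lemma 5.1.** *Suppose $x\in\operatorname{LNS}(t)$ becomes divisible by $m$ on some refinement, for every $m\ge1$. Then $x=0$. If this holds for all powers $m$ of one prime, then $x$ is torsion.*

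*Proof.* In either case the image of $x$ in $H^1(X_t,\Lambda)$ is torsion. Let $m_0$ kill the torsion of this group, and let $N$ be the left-hand group in (2). If $x=my$ on a refinement, then $m_0y\in N$, so $m_0x\in mN$. If $x=mm_0y$, then likewise $x\in mN$. Both claims follow, since $N$ is finitely generated. ∎

We will use the following description of roots.

**(∗)** The $m$-th roots of $\overline{\mathcal E}$ are the sections of the finite constructible sheaf $\overline{\mathcal E}/m\overline{\mathcal M}$. The $m$-th roots of $\mathcal E$ lifting a given root of $\overline{\mathcal E}$ are the sections of a $\mu_m$-gerbe.

**Proposition 5.2.** *Let $\mathcal E$ be an $\mathcal M$-torsor over a trait. If its generic class is zero, so is its special class. If its special class is zero, its generic class is torsion.*

*Proof.* If the generic class is zero, then $\mathcal E_\eta$ has an $m$-th root after an extension of the trait. The root extends by Theorem 4.1. Apply Lemma 5.1 to the special fibre.

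If the special class is zero, the special fibre of $\mathcal E$ has an $m$-th root after an extension. For $m$ invertible in $R$, this root lifts to $X_T$, by (∗), (P) and proper base change for $H^2(\mu_m)$. Apply Lemma 5.1 to the generic fibre. ∎

Apply the proposition to powers of $\mathcal E$. On a noetherian base, the locus where the class is torsion is then stable under specialization and generization. It is therefore open and closed. This completes the proof of Theorem A.

## 6. Properness

From now on $f$ is projective.

**A curve section.** The strata of a geometric fibre are smooth, of codimension $\operatorname{rank}\Lambda$. By Bertini's theorem, étale locally on $S$ we can cut $X$ by $n-1$ hyperplanes transverse to all strata. This gives a proper vertical log curve $C\subset X$.

Each $C_t$ meets every node stratum. Its preimage $\widetilde C_v$ in $\widetilde X_v$ is smooth, and it is connected by the connectedness theorem [Jo]. So the dual graph of $C_t$ is a dual graph of $X_t$. We use it as $\Gamma$ from now on. In particular, $\Omega_t\to H^0(C_t,\Lambda)$ is injective.

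**Proof that the diagonal is finite.** Keep the notation $Z,Z_1,Z_2$ of §3, with $\mathcal E$ bounded and $T$ noetherian. The locus where $\mathcal E|_C$ is trivial is finite over $T$ [MW, Theorem A]. Replace $T$ by this locus and, working locally, trivialize $\mathcal E|_C$.

Then $Z$ maps into the open subspace of $Z_1$ on which the universal section restricts to the given one on $C$. This subspace is étale over $T$ and injective on geometric points, so it is open in $T$. Steps 2 and 3 of §3 now show that $Z\to T$ is of finite type and has affine fibres.

The map $Z\to T$ is a monomorphism in the fs category, and fs fibre products are finite over ordinary ones. So its ordinary diagonal is finite, and it is separated. The injectivity in A(3) gives the valuative criterion for $Z\to T$. A proper morphism with affine fibres is finite. ∎

The next result is a combinatorial form of the weight–monodromy theorem for $H^1$. The use of the Hodge index theorem for that purpose is known in the semistable case; see [Ac], which also credits unpublished work of Kajiwara. We give a direct proof of the form we need.

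**Proposition 6.1.** *Let $t$ be a log point and $h:Q\to\mathbb N$ a local homomorphism. Then the map $y\mapsto h\langle-,y\rangle$ is a surjection $Y_t\otimes\mathbb Q\to\operatorname{Hom}(H_t,\mathbb Q)$.*

*Proof.* After refinement we may assume $Q=\mathbb N$. Write $X=X_t$.

*The simplicial case.* Suppose all stalks of $\overline M_X$ are simplicial. Then the $\rho_\beta$ identify $\overline{\mathcal M}\otimes\mathbb Q$ with the direct image of $\mathbb Q$ from the normalization. By (N), $H^1(X,\overline{\mathcal M})$ is torsion. So each element of $\operatorname{Hom}(H_t,\mathbb Q)$ comes from some $\omega\in\Omega_t\otimes\mathbb Q$.

We may modify $\omega$ by $d\psi$, for any function $\psi$ from the vertices to $\mathbb Q$. The slope of $d\psi$ along an edge $e$ from $v$ to $v'$ is $(\psi(v')-\psi(v))/\ell_e$.

The slopes on the two sides of a node are opposite. The pushforwards to $X$ of the divisors $D_v(\omega)$ therefore sum to zero as a cycle. Intersecting with $c(\omega)$ and an ample class $L$ gives
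$$\sum_vD_v(\omega)\cdot L^{n-1}=0,\qquad\sum_vD_v(\omega)^2\cdot L^{n-2}=0\quad(n\ge2).\tag3$$

The map $\psi\mapsto(D_v(d\psi)\cdot L^{n-1})_v$ is, up to sign, the Laplacian of a connected graph with positive weights. Its image consists of all vectors with sum zero. By the first identity in (3), we can arrange that $D_v(\omega)\cdot L^{n-1}=0$ for every $v$.

If $n=1$, this says that $c(\omega)$ is numerically trivial. If $n\ge2$, the Hodge index theorem gives $D_v(\omega)^2\cdot L^{n-2}\le0$, with equality only if $D_v(\omega)$ is numerically trivial [SGA6, XIII]. The second identity in (3) forces equality for every $v$. So $c(\omega)$ is numerically trivial, which means that $\omega\in Y_t\otimes\mathbb Q$.

*The general case.* Choose a projective subdivision $p:X'\to X$ with simplicial stalks ([KKMS], [ACMW, §4]). After a further refinement $\mathbb N\to\frac1d\mathbb N$, it is saturated over $t$. Since $p$ has connected fibres, $H^1(X,\mathbb Z)$ injects into $H^1(X',\mathbb Z)$. Since $p$ is surjective, it reflects numerical triviality. It therefore suffices to show that any $\omega'\in H^0(X',\Lambda')$ with $c(\omega')=0$ is pulled back from $X$.

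The reduced fibre of $p$ over a geometric point $x$ is the central fibre of a toric modification of $\operatorname{Spec}k[P]$. At each torus-fixed point we have $\Lambda'=\Lambda_x$. The fixed points are connected by the toric curves belonging to the interior walls of the subdivision.

On such a curve, $\omega'$ lifts to a pair of elements of $P^{gp}$. Their difference is the primitive normal to the wall multiplied by the degree of $c(\omega')$ on the curve, up to sign. This degree is zero. So $\omega'$ has the same value in $\Lambda_x$ at all fixed points.

Every orbit closure in the fibre contains a fixed point, so $\omega'$ comes from this value on the whole fibre. By (P), $\omega'$ lies in the subsheaf $\Lambda\subset p_*\Lambda'$. ∎

Call a collection of log points of $\operatorname{LogPic}$ *limited* if they all lift, after refinement, to one log scheme over $\operatorname{LogPic}$ that is of finite type over $S$.

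**Lemma 6.2.** *For fixed $m$, the $m$-th roots of the members of a limited collection form a limited collection.*

*Proof.* Let $\mathcal F$ be a bounded $\mathcal M$-torsor over $W_0$, with $W_0$ of finite type. Cover $W_0$ by finitely many charts $Q$, and let $W_1$ be the union of the base changes along $Q\to\frac1mQ$. Let $W_2$ be the stack of $m$-th roots of $\mathcal F$ on *strict* $W_1$-schemes.

This stack is algebraic and of finite type. Indeed, in (∗), the direct image of a finite constructible sheaf is constructible. The stack of sections of a $\mu_m$-gerbe is of finite type by [AOV, Theorem C.2].

Let $\mathcal E$ be an $m$-th root of $\mathcal F_t$, for a log point $t\to W_0$. After refinement, $t$ lifts to $W_1$. Let $t_i$ be the same point with the log structure of $W_i$, and let $Q_i$ be its monoid.

The root defines a section $\sigma$ of $\overline{\mathcal F}_t/m$, and hence a section of the induced $\Lambda/m$-torsor. The obstruction to lifting the latter section over $t_0$ lies in $H^1(X_t,Q_0^{gp}/m)$. It vanishes over $t_1$, so there is a lift $\sigma_1$ over $t_1$.

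The difference $\sigma-\sigma_1$ is a constant in $\overline M_t^{gp}/m$. Rescaling the isomorphism $\mathcal E^m\simeq\mathcal F_t$ makes it zero. The $\mu_m$-gerbe attached to $\sigma_1$ is the same over $t_1$ and over $t$. Hence $\mathcal E$ comes from $W_2(t_1)$. A finite type atlas of $W_2$ proves the lemma. ∎

**End of the proof of Theorem B.** Since $\operatorname{LogPic}^\tau$ is open and closed, it suffices to show that its log points are limited. By noetherian induction we may assume $S$ integral and make strict dominant base changes of finite type. Using Lemma 2.4, we arrange the following.

- The log structure of $S$ is split, with constant monoid $Q$. The graph $\Gamma$ and its lengths are constant.
- The normalized components of the fibres form flat families with geometrically integral fibres.
- The groups $\Omega$ and $H^1(X_s,\mathbb Z)$ are constant and come from classes on $X$. One integer $m$ kills the torsion of every $H^1(X_s,\Lambda)$.

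By Lemma 6.2, it suffices to treat those $\mathcal E\in\operatorname{LogPic}^\tau(t)$ whose $\Lambda$-torsor is trivial. They have the form $E\otimes a$. After refinement $\overline M_t=\mathbb N$; let $h:Q\to\mathbb N$ be the structure map.

*Bounding $E$.* Let $\omega_i$ be a basis of $\Omega$. By (2), $E$ is numerically a rational combination of the $c(\omega_i)$. Multiplying $E\otimes a$ by an element of $\partial\Omega$ does not change $\mathcal E$, so we may assume that the coefficients lie in $[0,1]$.

The numbers $E\cdot L^{n-1}$ and $E^2\cdot L^{n-2}$ on the normalized components are then bounded independently of $t$ and $\mathcal E$. By the finiteness theorems of Kleiman and Raynaud [SGA6, XIII.3.5, 3.13], all such $E$ lie in one open subspace $P_0\subset\operatorname{Pic}_{X/S}$ of finite type.

*Bounding $a$.* Let $y_j$ be a basis of $Y$ at the geometric generic point. The classes $c(y_j)$ are numerically trivial on all fibres. Multiplying by $\partial y_j$ therefore preserves the numerical class of $E$, and keeps $E$ in $P_0$. By Proposition 6.1 we can arrange that
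$$\bar a=\sum_j\epsilon_j\,h\langle-,y_j\rangle,\qquad0\le\epsilon_j\le1 .$$
Put $N=\sum_j\max_e|y_j(e)|$. By (1), $|\bar a(\gamma)|\le N\,h(\ell(\gamma))$ for every cycle $\gamma$. The constant $N$ does not depend on $h$.

Let $Q_N$ be the saturation in $Q^{gp}\oplus H$ of the monoid generated by $Q$ and the elements $N\ell(\gamma)\pm\gamma$, for simple cycles $\gamma$. The log scheme
$$D=S\times_{\operatorname{Spec}\mathbb Z[Q]}\operatorname{Spec}\mathbb Z[Q_N]$$
is of finite type. It represents the homomorphisms $a:H\to\mathbb G_{\log}$ satisfying these inequalities, and their torsors are bounded. Thus $\mathcal E$ lifts to $P_0\times_SD$, and hence to a fixed finite type atlas of it. ∎

## 7. The log abelian variety

Put $\mathbb G_{trop}=\mathbb G_{\log}/\mathbb G_m$. Given a pairing $H\times Y\to\overline M_S^{gp}$, let $\operatorname{Hom}(H,\mathbb G_{trop})^{(Y)}$ be the subsheaf of those $a$ for which, at each point, every $x\in H$ admits $y,y'\in Y$ with $\langle x,y\rangle\le a(x)\le\langle x,y'\rangle$.

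For a semiabelian $G$ with torus $\operatorname{Hom}(H,\mathbb G_m)$, let $G_{\log}$ be its pushout to $\operatorname{Hom}(H,\mathbb G_{\log})$. Let $G^{(Y)}_{\log}$ be the preimage of the subsheaf above.

By [KKN2, Definition 4.1], a sheaf of abelian groups $A$ is a *log abelian variety* if the following hold.

- **(I)** Over each geometric point, $A=G_{\log}^{(Y)}/Y$ for a polarizable log 1-motif $[Y\to G_{\log}]$.
- **(II)** Étale locally there are a semiabelian scheme $G$, an admissible pairing, and an exact sequence
$$0\to G\to A\to\operatorname{Hom}(H,\mathbb G_{trop})^{(Y)}/\overline Y\to0,$$
where $\overline Y$ is the image of $Y$.
- **(III)** The diagonal of $A$ is finite.

To define admissibility for a pairing with values in $Q^{gp}$, let $H_F$ and $Y_F$ be the subgroups whose pairings all lie in $F^{gp}$. The pairing is *admissible* if, for each face $F$ and each $h:F\to\mathbb R_{\ge0}$ with kernel $F'$, the induced real pairing between $H_F/H_{F'}$ and $Y_F/Y_{F'}$ is nondegenerate.

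### One fibre

Fix a log point $s$. Put $H=H_s$, $Y=Y_s$ and $G=\operatorname{Pic}^0(X_s)_{red}$. The algebraically trivial $\mathcal N$-torsors form the group $G_{\log}(s)$. So $\partial$ defines a log 1-motif $\mathsf M=[Y\to G_{\log}]$.

**Proposition 7.1.** *The pairing (1) on $H\times Y$ is admissible, and $\mathsf M$ is polarizable. For any homomorphism $Q\to Q'$ of fs monoids, a map $a:H\to Q'^{gp}$ satisfies the condition $(Y)$ if and only if $|a(\gamma)|$ is at most a multiple of $\ell(\gamma)$ for every cycle $\gamma$.*

*Proof.* For $y\in Y$, the class $c(y)$ has degree zero on each component of $C_s$. So the slopes of $y$ form an element of $H_1(\Gamma)$. Let $\phi(y)$ be its image in $H$. By (1),
$$\langle\phi(y),y'\rangle=\sum_ey(e)\,y'(e)\,\ell_e .\tag4$$
For $y=y'\ne0$ this is nonzero, so $\phi$ is injective. By Proposition 6.1, $\phi$ has finite cokernel.

By (4), $Y_F$ consists of the $y$ supported on edges with length in $F$, and $\phi$ identifies $Y_F$ with $H_F$ rationally. Applying $h$ to (4) gives a positive semidefinite form on $Y_F\otimes\mathbb R$ with kernel $Y_{F'}\otimes\mathbb R$. This proves admissibility.

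By (1), the condition $(Y)$ implies the bound on cycles. Conversely, suppose the bound holds. The flow $y$ is a sum of cycles in its support, so $|a(\phi y)|\le N\langle\phi y,y\rangle$ for some $N$. Any $x\in H$ has a positive multiple of the form $\phi(y)$. Saturation then gives $|a(x)|\le\langle x,Ny\rangle$.

Restriction to $C_s$ gives a morphism $r:\mathsf M\to\mathsf M_C$. The target has a polarization $\lambda$ [MW, Corollary B and its proof]. The morphism $r$ is injective on lattices.

We claim that $r$ has finite kernel on abelian parts. First, $\operatorname{Pic}X_s\to\prod\operatorname{Pic}\widetilde X_v$ is affine [SGA6, XII]. Second, a connected finite étale cover of $\widetilde X_v$ stays connected over $\widetilde C_v$, by the connectedness theorem. So $\operatorname{Pic}\widetilde X_v\to\operatorname{Pic}\widetilde C_v$ is injective on torsion of order prime to the characteristic. The claim follows.

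Now consider $r^*\lambda r:\mathsf M\to\mathsf M^*$. By the claim, it induces a polarization of the abelian part. It pairs each nonzero $y\in Y$ with itself into $Q\smallsetminus0$. Its lattice map is thus injective, and it has finite cokernel since $\operatorname{rank}Y=\operatorname{rank}H$. The compatibility of its lattice and torus maps is inherited from $\lambda$. These are the conditions defining a polarization [KKN2, §2]. ∎

Hence $G^{(Y)}_{\log}/Y$ is a log abelian variety [KKN2, §§3–4]. On any log point over $s$, its value is the group of bounded algebraically trivial $\mathcal N$-torsors modulo $Y$. That is the value of $\operatorname{LogPic}^0$, which proves the last assertion of Theorem C.

### The smoothness hypothesis

If $H^2(X_s,\mathcal O)=0$ for all $s$, line bundles are unobstructed.

In characteristic zero the fibres are Du Bois, so the sheaves $R^if_*\mathcal O$ are locally free and commute with base change ([DJ], [Ko, §2.5]). Over an artinian local ring $(R,\mathfrak m)$, the exponential identifies the deformations of the trivial line bundle with $\mathfrak m\,H^1(X_R,\mathcal O)$. This functor preserves surjections, so again $\operatorname{Pic}_{X/S}$ is smooth along its zero section.

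Assume this smoothness from now on. Then $G=\operatorname{Pic}^0_{X/S}$ is a smooth open subgroup of $\operatorname{Pic}_{X/S}$ with semiabelian fibres. By Lemma 2.5 it injects into $\operatorname{LogPic}$, so it is separated by Theorem B. Locally it is quasi-finite over the scheme $\operatorname{Pic}^0_{C/S}$, by Lemma 2.2 for the torus and the proof of Proposition 7.1 for the abelian part. So it is locally a semiabelian scheme.

### Families

Put $A=\operatorname{LogPic}^0$. We use three further sheaves on log schemes over $S$:

- $\mathcal T$, the sheaf of classes of bounded $\overline{\mathcal N}$-torsors;
- $\mathcal B$, the sheaf of classes of bounded $\mathcal N$-torsors that are algebraically trivial on all geometric fibres;
- $\mathcal Y\subset f_*\Lambda$, the preimage of $\mathcal B$ under $\partial$.

**Lemma 7.2.** *Algebraic triviality of a bounded $\mathcal N$-torsor is an open condition, and there are exact sequences*
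$$0\to G\to\mathcal B\to\mathcal T\to0,\qquad0\to\mathcal Y\to\mathcal B\to A\to0 .$$

*Proof.* Let $T$ be strictly henselian and noetherian, with closed point $t$. We first show that every element of $\mathcal B(t)$ lifts to an $\mathcal N$-torsor on $X_T$.

Its $\overline{\mathcal N}$-torsor extends by Proposition 2.3. As in §3, the lifts of that extension form an algebraic space $V$, which is a pseudo-torsor under $\operatorname{Pic}$. A chart of $T$ splits $\mathcal N\to\overline{\mathcal N}$ over all artinian quotients of $T$, compatibly. This gives a formal section of $V$. The completion of $V$ there is isomorphic to that of $\operatorname{Pic}$ at zero. So $V$ is smooth at that point and has a section through it. As $G(T)\to G(t)$ is surjective, we can adjust the section to have the required closed fibre.

Next let $b$ be a bounded $\mathcal N$-torsor over a trait, with algebraically trivial closed fibre. After an extension, its closed fibre has an $m$-th root in $\mathcal B(t)$. Lift this root to $b'$. By (P), $b-mb'$ comes from a line bundle that is trivial on the closed fibre, hence from a section of $G$. So the Néron–Severi class of the generic fibre of $b$ is divisible by $m$. This holds for every $m$, so the class is zero.

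Thus algebraic triviality is stable under generization. It is also open on each log stratum, because there $\mathcal N\to\overline{\mathcal N}$ splits locally on the base and $G$ is open. It is therefore an open condition.

Surjectivity in the first sequence now follows from the lifting just proved. Surjectivity in the second follows by extending a section of the $\Lambda$-torsor, using (P). The kernels are given by the long exact cohomology sequences and Lemma 2.5. ∎

In particular, $\mathcal Y$ is a constructible étale sheaf on $S$, with stalks $Y_u$. By Lemma 2.5 it injects into $\mathcal T$. We obtain an exact sequence
$$0\to G\to A\to\mathcal T/\mathcal Y\to0 .\tag5$$

Fix a geometric point $s$ of $S$, and write $Q,\Gamma,H,Y$ for its data. On a small étale neighbourhood, $Q$ is a chart and the elements of $Y$ extend to sections of $\mathcal Y$. We may also assume that the dual graph $\Gamma_u$ of each $C_u$ is obtained from $\Gamma$ by contracting the edges whose lengths vanish at $u$. This gives inclusions
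$$H^1(X_u,\mathbb Z)\subset H^1(\Gamma_u,\mathbb Z)\subset H^1(\Gamma,\mathbb Z).$$

**Lemma 7.3.** *For all $u$ near $s$:*

1. *$H^1(X_u,\mathbb Z)=H^1(X_s,\mathbb Z)\cap H^1(\Gamma_u,\mathbb Z)$.*
2. *$Y\to Y_u$ is surjective.*

*Proof.* Both conditions are constructible, by Lemma 2.4 and the constructibility of $\mathcal Y$. We may therefore assume that $s$ and $u$ are the closed and geometric generic points of a trait $T$, which we may extend freely.

(1) A $\mathbb Z$-torsor on $X_u$ extends to $X_T$ by Theorem 4.1. Its monodromy on the closed fibre is obtained by composing with $H_1(\Gamma)\to H_1(\Gamma_u)$. This gives one inclusion.

Conversely, suppose a $\mathbb Z$-torsor on $X_s$ has no monodromy around contracted cycles. By Lemma 2.2 it is trivial on $X_s^F$, for $F=\mathbb N\pi$. The map $\mathbb Z\to\nu^F_*\mathbb Z$ is injective on $X_T$. So the torsor extends, exactly as in Proposition 2.3.

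(2) Let $\omega\in Y_u$ and $m\ge1$. After an extension, $\partial\omega=mb$ with $b\in\mathcal B(\eta)$. By A(3) and Proposition 5.2, the image of $b$ in $A(\eta)$ extends to $A(T)$ after enlargement. Lift this extension to $b'\in\mathcal B(T)$.

Then $b-b'_\eta=\partial\omega_1$ for some $\omega_1\in Y_u$. Also $mb'$ vanishes in $A(\eta)$, hence in $A(T)$. So $mb'=\partial\omega_2$ for some $\omega_2\in\mathcal Y(T)=Y$. It follows that $\omega=m\omega_1+\omega_2$. The cokernel of $Y\to Y_u$ is thus divisible and finitely generated, so it is zero. ∎

**Proof of Theorem C.** Work on the neighbourhood given by Lemma 7.3. An $\overline{\mathcal N}$-torsor on $X_T$ has a monodromy homomorphism $H_1(\Gamma)\to\overline M^{gp}_{T,t}$ at each geometric point $t$. These homomorphisms are compatible with generization. On a noetherian scheme, compatible germs of a constructible sheaf form a section. So we obtain a map
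$$\mathcal T\to\operatorname{Hom}(H_1(\Gamma),\mathbb G_{trop}).$$

We compute this map on stalks. Let $t$ lie over $u$. By Proposition 2.3, the stalk of $\mathcal T$ consists of the elements of $H^1(X_u,\mathbb Z)\otimes\overline M_t^{gp}$ that are bounded on the cycles of $\Gamma_u$.

Boundedness on $\Gamma$ means vanishing on contracted cycles together with boundedness on $\Gamma_u$. By Lemma 7.3(1), the stalk therefore consists of the elements of $\operatorname{Hom}(H,\overline M_t^{gp})$ that are bounded on the cycles of $\Gamma$. Proposition 7.1 now gives
$$\mathcal T\simeq\operatorname{Hom}(H,\mathbb G_{trop})^{(Y)}.$$
By Lemma 7.3(2), this isomorphism identifies $\mathcal Y$ with $\overline Y$. The pairing is admissible, so (5) is the sequence required by (II).

Over a geometric point, $(E,a)\mapsto E\otimes a$ defines a map $G_{\log}^{(Y)}\to\mathcal B$. It is a morphism of extensions of $\mathcal T$ by $G$, hence an isomorphism. So $A=G_{\log}^{(Y)}/Y$, and Proposition 7.1 gives (I).

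Condition (III) follows from Theorem B. ∎

**Corollary 7.4.** *Under the smoothness hypothesis of Theorem C, suppose that $f$ is projective and $S$ is log regular, with locus of trivial log structure $U$. Then the restriction of $\operatorname{LogPic}^0$ to strict $S$-schemes is a smooth group algebraic space with the Néron mapping property for the abelian scheme $\operatorname{Pic}^0_{X_U/U}$.*

*Proof.* By (5), this restriction is an extension of an étale group space by $G$. The mapping property follows from A(4) and the first assertion of Proposition 5.2. ∎
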